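# Finite-Temperature Monte Carlo Without Sign Problem or Constraint Bias for Weakly Coupled Fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an exact auxiliary-field Monte Carlo method for fermions in the grand-canonical ensemble. The fields couple to differences of fermion operators in imaginary time. For a real Hamiltonian we prove that every determinant is positive when the coupling is below a constant times $T/\ln^2(W/T)$, where $W$ is the one-body energy scale. This holds at every system size and filling, and for arbitrary hopping. With a smaller constant, the sampling converges in a logarithmic number of sweeps, has bounded estimators, and extends to complex Hamiltonians with no phase problem. No trial propagator or time step enters.

---

Determinant Monte Carlo [1] turns the thermal trace of an interacting fermion system into an average over free fermions in random fields. In special cases a symmetry makes the weights positive [2]. Without one, as in the doped repulsive Hubbard model, the average sign is found to fall exponentially with volume and inverse temperature [3].

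Zhang [4] removed this decay by discarding a path once a partial trace, completed with a trial propagator, changes sign. His method has since been made self-consistent [5] and extended to complex weights [6]. It can be run at any coupling, but its bias has no known bound, and releasing the constraint [7] brings back the signs. Exact positive representations that need no symmetry were recently obtained by writing the Gibbs state as a mixture of Gaussian states [8–10]. At low temperature they require a coupling exponentially small in $1/T$.

In this Letter we give an exact, sign-free method for couplings that are linear in $T$, up to a logarithm. We first derive a new decoupling of the interaction. We then bound the resulting fermion matrix uniformly in the fields, which gives positivity. Finally we construct a sampling algorithm and prove that its cost is polynomial. The guarantees are confined to weak coupling, and all results are analytical.

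We consider $N$ spin-orbitals at temperature $T=1/\beta$, with
$$
H=H_0+V,\qquad H_0=\sum_{ab}h_{ab}c_a^\dagger c_b,\qquad V=\sum_{l=1}^M U_l\,q_l\,q_l'. \tag{1}
$$
Both parts are Hermitian, and $h$ includes the chemical potential. Each factor $q_l$ or $q'_l$ has the form $c_ac_b^\dagger-\frac12\delta_{ab}$. We call $a$ its row orbital and $b$ its column orbital. The two factors of a term share no orbital.

Up to a constant, every number-conserving two-body Hamiltonian has this form: in each quartic monomial, pair repeated orbitals with each other and move the one-body remainder into $h$. We call $H$ real if $h$ and all $U_l$ are real.

With $\|\cdot\|$ the operator norm, define
$$
J=\max_a\Big(\sum_{l\ni a}|U_l|^{1/2}\Big)^2,\qquad W=\max(\|h\|,2T),
$$
$$
\Lambda=4+\frac4\pi(1+\ln\beta W),\qquad g=\beta J\Lambda^2. \tag{2}
$$
The sum runs over the terms that contain orbital $a$. For the Hubbard model $J=|U|$. Write $Z={\rm Tr}\,e^{-\beta H}$ and $Z_0={\rm Tr}\,e^{-\beta H_0}$. We will prove three statements.

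**(A)** For every $g$, the ratio $Z/Z_0$ is exactly the mean of the determinant $D(X)$ in Eq. (7) over $M$ independent auxiliary fields.

**(B)** If $H$ is real and $g<\ln17$, then $D(X)>0$ for every $X$.

**(C)** If $g\le1/48$, with $H$ real or complex, there is a Markov chain $X_n$ with the following properties. Each time-ordered product $O$ of $m$ annihilation and $m$ creation operators has an estimator $O(X)$ satisfying
$$
|O(X)|\le B_m\equiv\big[\sqrt m\,(1+\Lambda/4)\big]^m,\qquad
\big|\mathbb E\,O(X_n)-\langle O\rangle\big|\le B_m\,M\,e^{-n/(3M)}. \tag{3}
$$
The samples carry no weights. After $h$ is diagonalized, a step takes ${\cal O}(M(M+N))$ arithmetic operations on average.

We start from the free Green's function,
$$
G(\tau)=\frac{e^{-\tau h}}{1+e^{-\beta h}}=T\sum_\omega\frac{e^{-i\omega\tau}}{h-i\omega},\qquad0<\tau<\beta,
$$
where $\omega$ runs over odd multiples of $\pi T$. We extend $G$ antiperiodically and let $G(0)$ be the mean of its one-sided limits, so that $G_{ab}(0)=\langle c_ac_b^\dagger-\frac12\delta_{ab}\rangle_0$. The Dyson series and Wick's theorem give the usual interaction expansion [11],
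$$
\frac Z{Z_0}=\sum_{k_1,\dots,k_M\ge0}\ \prod_l\frac{(-\beta U_l)^{k_l}}{k_l!}\ \overline{\det\big[G_{a_ub_v}(\tau_u-\tau_v)\big]}. \tag{4}
$$
Term $l$ occurs at $k_l$ times, and the bar averages these uniformly over $[0,\beta)$. The indices $u,v$ run over both factors of every vertex. The series converges absolutely because the Hilbert space is finite.

The standard decoupling attaches an independent Ising spin to each vertex. When $k$ vertices fall on one orbital, their block of the matrix in Eq. (4) can have norm of order $k$. Such events occur at any nonzero coupling, so the matrix has no uniform bound. However, subtracting neighboring rows and columns changes a determinant only by a known factor. We make this subtraction before introducing the spins.

Fix $0<z\le\ln17$ and set $\epsilon_l=(\beta|U_l|/z)^{1/2}$. The field $x_l$ of term $l$ is drawn from a distribution $p(dx_l)$ in three steps.

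(a) Choose an order $k$ with probability
$$
p_k=\frac{z^k}{16\,k!}\quad(k\ge1),\qquad p_0=1-\frac{e^z-1}{16}. \tag{5}
$$
If $k=0$, the term is *empty* and nothing more is drawn.

(b) Draw $k$ uniform times and sort them as $\tau_1<\dots<\tau_k$. Put $\tau_0=\tau_k-\beta$. For an antiperiodic function $\psi$ define
$$
d_j\psi=\psi(\tau_j)-\psi(\tau_{j-1}),\qquad j=1,\dots,k .
$$
In particular $d_1\psi=\psi(\tau_1)+\psi(\tau_k)$. Each of the two factors of the term receives $k$ *legs*, one for each $d_j$. The $k$ legs of one factor form a *string* of amplitude $\epsilon_l$.

(c) Give the $2k$ legs signs $s_u=\pm1$, uniformly subject to their product being $1$. Then multiply the $k$ signs of the second string by $-U_l/|U_l|$.

A configuration $X=\{x_1,\dots,x_M\}$ has distribution $p(dX)=\prod_lp(dx_l)$. Between any two legs we define
$$
\Gamma_{uv}=\sqrt{\epsilon_u\epsilon_v}\;d_u\,d'_v\,G_{a_ub_v}(\tau-\tau'), \tag{6}
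$$
where $d_u$ acts on $\tau$ and $d'_v$ on $\tau'$. We write $\Gamma[F,F']$ for the matrix whose rows and columns are the legs of two collections of strings $F$ and $F'$. With $S_X={\rm diag}(s_u)$, statement (A) reads
$$
\frac Z{Z_0}=\int p(dX)\,D(X),\qquad D(X)=\det\big(1+S_X\Gamma[X,X]\big). \tag{7}
$$

To prove it, expand in principal minors:
$$
D(X)=\sum_A\Big(\prod_{u\in A}s_u\Big)\det\Gamma[A,A].
$$
Suppose $A$ contains some but not all legs of a term. Flipping one sign of that term inside $A$ and one outside preserves $p$, so the contribution averages to zero. Only unions of complete terms survive.

The linear map from the values $\psi(\tau_j)$ to the differences $d_j\psi$ has determinant $2$. It acts on the rows and on the columns of two strings. Each complete term therefore multiplies the determinant in Eq. (4) by $16\,\epsilon_l^{2k}$. Including its probability and its signs, the term contributes
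$$
p_k\cdot16\,\epsilon_l^{2k}\,\big(-U_l/|U_l|\big)^k=\frac{(-\beta U_l)^k}{k!}.
$$
The fields of the terms outside $A$ integrate to $1$. We recover Eq. (4), which proves (A).

We next show that the differences make $\Gamma$ bounded, however many vertices are present. Suppose the strings of $F$ with any given row orbital have total amplitude at most $w$. Suppose the strings of $F'$ with any given column orbital have total amplitude at most $w'$. Then
$$
\|\Gamma[F,F']\|\le\Lambda\sqrt{ww'}. \tag{8}
$$

The difficulty is the jump of $G$ at $\tau=0$, which is also the obstacle in determinant bounds [12]. The jump is diagonal in the orbitals, so we split it off. Write $G=\sigma\,1+G^r$, where $\sigma$ is antiperiodic, $\sigma(0)=0$, and
$$
\sigma(\tau)=\frac{\cosh[W(\beta/2-\tau)]}{2\cosh(W\beta/2)}=T\sum_\omega\frac{i\omega\,e^{-i\omega\tau}}{\omega^2+W^2},\qquad0<\tau<\beta .
$$
Correspondingly, $\Gamma=\Gamma^\sigma+\Gamma^r$.

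The total variation of $\sigma$ over an interval of length $\beta$ is at most $2$. Hence $\sum_j|d_j\sigma(\cdot-\tau')|\le2$ for every string and every $\tau'$. Each $d'_v$ involves two evaluations, so
$$
\sum_u\sqrt{\epsilon_u}\,|\Gamma^\sigma_{uv}|\le4w\sqrt{\epsilon_v},\qquad
\sum_v|\Gamma^\sigma_{uv}|\sqrt{\epsilon_v}\le4w'\sqrt{\epsilon_u}.
$$
The Schur test gives $\|\Gamma^\sigma\|\le4\sqrt{ww'}$.

The remainder $G^r$ is continuous. Since $h$ is Hermitian with $\|h\|\le W$, its Fourier coefficients obey
$$
\left\|\frac{W^2-i\omega h}{(h-i\omega)(\omega^2+W^2)}\right\|\le r(\omega)\equiv\frac{W}{|\omega|\sqrt{\omega^2+W^2}}
=\frac{2W}\pi\int_0^{\pi/2}\frac{d\phi}{\omega^2+W^2\sin^2\phi}. \tag{9}
$$
For a unit vector $\alpha$ on the legs of $F$, put
$$
\rho_a(\omega)=\sum_{u:\,a_u=a}\alpha_u\sqrt{\epsilon_u}\,d_ue^{i\omega\tau}.
$$
Define $\rho'$ likewise from a unit vector $\alpha'$ on $F'$, using column orbitals. The Cauchy–Schwarz inequality gives
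$$
|\alpha^\dagger\Gamma^r\alpha'|^2\le\Big(T\sum_\omega r\,|\rho|^2\Big)\Big(T\sum_\omega r\,|\rho'|^2\Big). \tag{10}
$$

By Eq. (9), it suffices to bound $Q=T\sum_\omega|\rho|^2/(\omega^2+\lambda^2)$ for each $\lambda>0$. Introduce $\psi(\tau)=T\sum_\omega e^{-i\omega\tau}\rho(\omega)/(\omega^2+\lambda^2)$. Then
$$
Q=\int_0^\beta\big(|\dot\psi|^2+\lambda^2|\psi|^2\big)d\tau=\sum_u\alpha_u^*\sqrt{\epsilon_u}\,d_u\psi_{a_u}. \tag{11}
$$

Take an interval $I=[\tau_{j-1},\tau_j]$ with length $\ell$ and midpoint $\bar\tau$. The function $\chi(\tau)=\cosh[\lambda(\tau-\bar\tau)]/\cosh(\lambda\ell/2)$ equals $1$ at both ends, so $d_j\psi_a=\int_I(\chi\dot\psi_a+\dot\chi\psi_a)$. Also $\int_I(\chi^2+\dot\chi^2/\lambda^2)=(2/\lambda)\tanh(\lambda\ell/2)$. By Cauchy–Schwarz,
$$
|d_j\psi_a|^2\le\min(\beta,2/\lambda)\int_I\big(|\dot\psi_a|^2+\lambda^2|\psi_a|^2\big)d\tau .
$$
The intervals of a string tile an interval of length $\beta$. Summing over legs therefore gives $\sum_u\epsilon_u|d_u\psi_{a_u}|^2\le w\min(\beta,2/\lambda)\,Q$. Combined with the last expression in Eq. (11), this yields $Q\le w\min(\beta,2/\lambda)$.

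We insert this in Eq. (9) and split the integral at $\phi=2/(\beta W)\le1$:
$$
T\sum_\omega r|\rho|^2\le\frac{2w}\pi\int_0^{\pi/2}\min\Big(\beta W,\frac2{\sin\phi}\Big)d\phi
\le\frac{4w}\pi\Big(1+\ln\cot\frac1{\beta W}\Big)\le\frac{4w}\pi(1+\ln\beta W).
$$
The same bound holds for $\rho'$ with $w'$. Equation (10) and the bound on $\Gamma^\sigma$ now prove Eq. (8).

Every configuration has $w,w'\le(\beta J/z)^{1/2}$. For any two configurations we thus have
$$
\|\Gamma[X,Y]\|\le\theta\equiv\sqrt{g/z}. \tag{12}
$$
If $g<\ln17$, choose $z>g$, so that $\theta<1$. For real $H$, the function $\det(1+\kappa S_X\Gamma[X,X])$ is real and has no zero on $0\le\kappa\le1$. It equals $1$ at $\kappa=0$, so $D(X)>0$. This proves (B).

The analogue of Zhang's constraint for these fields is to introduce $x_1,x_2,\dots$ in turn, leave the remaining terms non-interacting, and require each partial determinant to be positive. A partial configuration also obeys Eq. (12). For $g<\ln17$ that constraint therefore never discards a path, and introduces no bias.

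Positivity alone does not ensure efficient sampling, and for complex $H$ the determinant still has a phase. The algorithm for (C) addresses both points. From now on we take $g\le1/48$ and $z=1/3$, so that $\theta\le1/4$.

We enlarge the configurations by giving each nonempty term a complex multiplier $\xi_l$, with $|\xi_l|\le2$, which multiplies its block of $S_X$. The original configurations have all $\xi_l=1$. We now have $\|S_X\Gamma[X,X]\|\le1/2$, so $D(X)\neq0$. Define the dressed matrix
$$
\Gamma^X[F,F']=\Gamma[F,F']-\Gamma[F,X]\,\big(1+S_X\Gamma[X,X]\big)^{-1}S_X\,\Gamma[X,F']. \tag{13}
$$
The middle factor $(1+S_X\Gamma)^{-1}S_X$ has norm at most $4$. For any configurations $F,F'$, whether or not they overlap with $X$, Eq. (12) gives
$$
\|\Gamma^X[F,F']\|\le\tfrac14+4\cdot\tfrac1{16}=\tfrac12. \tag{14}
$$
If $S_X$ is extended by zero to all legs under discussion, then $\Gamma^X=\Gamma(1+S_X\Gamma)^{-1}$. This gives the resolvent identities
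$$
\Gamma^X-\Gamma^Y=\Gamma^X(S_Y-S_X)\Gamma^Y=\Gamma^Y(S_Y-S_X)\Gamma^X. \tag{15}
$$

The dressed matrix also supplies the estimators. A string with $k=1$ and $\epsilon=1/4$ simply evaluates a function at one time. Taking one such string per orbital for $F$ and for $F'$ in Eq. (13) defines an $N\times N$ matrix $G^X(\tau,\tau')$. Equation (8) and $\|G\|\le1$ give
$$
\|G^X(\tau,\tau')\|\le1+4\cdot\frac{\Lambda\theta}4\le1+\frac\Lambda4 .
$$
For $O={\cal T}\prod_{i=1}^mc_{a_i}(\tau_i)c^\dagger_{b_i}(\tau_i')$ we set
$$
O(X)=\det\big[G^X_{a_ib_j}(\tau_i,\tau'_j)\big].
$$
At equal external times, the bare term of Eq. (13) takes the one-sided limit for the desired operator order. Hadamard's inequality gives $|O(X)|\le B_m$.

By Schur's formula, $D(X)O(X)$ is the determinant in Eq. (7) bordered by the external rows and columns. Its expansion is the one used for (A), with these rows and columns added to every minor. It therefore reproduces the interaction expansion of $Z\langle O\rangle/Z_0$. We conclude that
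$$
\langle O\rangle=\langle O(X)\rangle_D,\qquad\text{where}\quad\langle f\rangle_D\equiv\frac{\int p(dX)\,D(X)f(X)}{\int p(dX)\,D(X)}. \tag{16}
$$
These integrals are taken at $\xi_l=1$. They converge absolutely for bounded $f$, since $|D|\le(5/4)^{2\sum_l k_l}$.

We now construct the update of term $l$. Let $X'$ be $X$ with this term emptied. Inserting a field $x$ of order $k$, with multiplier $1$, changes the determinant by the factor
$$
R(x)=\det\big(1+S_x\Gamma^{X'}[x,x]\big).
$$
This matrix has size $2k$, so Eq. (14) gives $|R-1|\le\gamma^k-1$ with $\gamma=9/4$. Since $\gamma z=3/4$, Eq. (5) gives
$$
\sum_{k\ge1}p_k\gamma^k=\frac{e^{3/4}-1}{16}<0.07,\qquad
\sum_{k\ge1}k\,p_k\gamma^k=\frac{3e^{3/4}}{64}<0.1,
$$
$$
\eta\equiv\sum_{k\ge1}p_k(\gamma^k-1)=\frac{e^{3/4}-e^{1/3}}{16}<0.046 . \tag{17}
$$
The normalization $C=\int p(dx)R(x)$ thus satisfies $|C-1|\le\eta$ and $1/|C|<1.05$. The heat-bath operator
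$$
{\cal Q}_lf(X)=\frac1C\int p(dx)\,R(x)\,f(X'+x)
$$
leaves $\langle f\rangle_D$ unchanged, but its coefficients may be complex.

We replace it by a probabilistic move ${\cal P}_l$. First empty term $l$. Then insert a nonempty field $x$, with a multiplier on the circle $|\xi|=2$, with probability density
$$
\nu(x,\xi)=\gamma^{k+1}+2\,{\rm Re}\,\frac{R(x)}{C\,(\xi-1)} \tag{18}
$$
relative to $p(dx)$ and the uniform distribution of $\xi$. With the remaining probability, leave the term empty. Since $|\xi-1|\ge1$ and $2|R/C|\le2.1\gamma^k$, we have $0\le\nu\le2\gamma^{k+1}$. By Eq. (17), the total insertion probability is less than $1$.

Call a bounded measurable function $f$ *admissible* if it has two properties. First, it is holomorphic in the multipliers for $|\xi_l|<2$ and continuous up to the boundary. Second, setting $\xi_l=0$ gives the same value as emptying term $l$. The estimators $O(X)$ are admissible. The operator ${\cal Q}_l$ preserves admissibility, because $R$ and $1/C$ have both properties and obey the bounds above.

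On admissible functions, ${\cal P}_l={\cal Q}_l$. To see this, let $\Phi(\xi)=f(X'+(x,\xi))-f(X')$, so that $\Phi(0)=0$. Cauchy's formula gives the following averages over the circle:
$$
\langle\Phi\rangle=0,\qquad\Big\langle\frac\Phi{\xi-1}\Big\rangle=\Phi(1),\qquad
\Big\langle\frac\Phi{\xi^*-1}\Big\rangle=\Big\langle\frac{\xi\,\Phi}{4-\xi}\Big\rangle=0 .
$$
Hence $\langle\nu\Phi\rangle=(R/C)\,\Phi(1)$. Integrating over $x$ proves the equality.

The chain starts from the empty configuration $\emptyset$ and applies ${\cal P}_l$ to a uniformly chosen term at each step. Its transition operator ${\cal P}$ satisfies $\langle{\cal P}^nf\rangle_D=\langle f\rangle_D$ for every admissible $f$.

We bound its convergence by path coupling [13]. Let the distance between $X$ and $Y$ be the sum of $k_l(X)+k_l(Y)$ over the terms on which they differ. Any two configurations are joined by a shortest path whose links empty or fill one term. It therefore suffices to consider $Y=X+y$, where $y$ has order $k$ and occupies a term $l_0$ that is empty in $X$.

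We update the same term $l$ in both copies. If $l=l_0$, the copies can be made equal. For $l\ne l_0$, let $X'$ and $Y'$ be the copies with term $l$ emptied. Let $x_l$ be their common old field, and let $\tilde x_l$ be a proposed field of order $k'$.

If two $n\times n$ matrices $A_1,A_2$ have norm at most $1/2$, differentiating along the segment between them gives
$$
|\det(1+A_1)-\det(1+A_2)|\le(3/2)^{n-1}\|A_1-A_2\|_1,
$$
where $\|\cdot\|_1$ is the trace norm. Using Eq. (15) and $\|S_y\|\le2$, we obtain
$$
|R_Y(\tilde x_l)-R_X(\tilde x_l)|\le\tfrac43\,\gamma^{k'}\,\big\|\Gamma^{X'}[\tilde x_l,y]\big\|_2\,\big\|\Gamma^{Y'}[y,\tilde x_l]\big\|_2, \tag{19}
$$
where $\|\cdot\|_2$ is the Frobenius norm.

The background $X'$ depends on $l$. To remove this dependence, we use Eq. (15) again:
$$
\Gamma^{X'}[\tilde x_l,y]=\Gamma^X[\tilde x_l,y]+\Gamma^{X'}[\tilde x_l,x_l]\,S_{x_l}\,\Gamma^X[x_l,y].
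$$
Here $\|\Gamma^{X'}[\tilde x_l,x_l]S_{x_l}\|\le1$. Now take one proposal of order $k'$ for every $l\ne l_0$. Together they form a configuration $\tilde X$, so
$$
\Big(\sum_{l\ne l_0}\big\|\Gamma^{X'}[\tilde x_l,y]\big\|_2^2\Big)^{1/2}\le\big\|\Gamma^X[\tilde X,y]\big\|_2+\big\|\Gamma^X[X,y]\big\|_2\le\sqrt{2k}.
$$
The last step uses Eq. (14) and the fact that each matrix has $2k$ columns. The other ordering in Eq. (15) gives the same bound for the last factor of Eq. (19). By Cauchy–Schwarz,
$$
\sum_{l\ne l_0}|R_Y(\tilde x_l)-R_X(\tilde x_l)|\le\tfrac83\,\gamma^{k'}k. \tag{20}
$$
No spatial decay of $G$ has been assumed.

Averaging Eq. (20) over proposals and orders gives $\sum_{l\ne l_0}|C_Y-C_X|\le\frac83(0.07)k$. Equation (18) then gives
$$
\sum_{l\ne l_0}|\nu_Y-\nu_X|\le2\cdot\tfrac83\big[1.05+(1.05)^2(0.07)\big]\gamma^{k'}k\le6.2\,\gamma^{k'}k .
$$
We couple the two insertions with a common proposal and a common uniform number for acceptance. Exactly one copy accepts with density $|\nu_Y-\nu_X|$, and the distance then grows by $k'$. By Eq. (17), the mean distance after one step is at most
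$$
k-\frac kM+\frac{6.2\,k}M\sum_{k'\ge1}k'p_{k'}\gamma^{k'}\le k\Big(1-\frac1{3M}\Big).
$$
Thus ${\cal P}$ reduces Lipschitz constants by at least the factor $e^{-1/(3M)}$.

Let $f$ be admissible with $|f|\le B$. Its Lipschitz constant is at most $2B$, since distinct configurations are at distance at least $1$. The circle average of $\nu$ is $\gamma^{k+1}$. Hence each term of the chain has mean order below $1/4$ at all times, and the mean distance from $\emptyset$ is below $M/4$. For all $n,n'\ge0$ it follows that
$$
|{\cal P}^nf(\emptyset)-{\cal P}^{n+n'}f(\emptyset)|\le\tfrac12BM\,e^{-n/(3M)}. \tag{21}
$$
So ${\cal P}^nf(\emptyset)$ has a limit, and by the contraction ${\cal P}^nf(X)$ has the same limit for every $X$. Dominated convergence in $\langle{\cal P}^nf\rangle_D=\langle f\rangle_D$ identifies this limit as $\langle f\rangle_D$. Equations (16) and (21) prove Eq. (3).

Several points complete the algorithm.

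(i) To sample Eq. (18), propose order $k\ge1$ with probability $2\gamma^{k+1}p_k$, and otherwise leave the term empty. These probabilities sum to less than $1/3$. Draw the times, the signs and $\xi$, and accept with probability $\nu/(2\gamma^{k+1})$.

(ii) The integral $C$ need not be computed. Draw $j\ge0$ with probability $(1-\eta)\eta^j$, and draw $j$ independent fields from $p(dx)(\gamma^k-1)/\eta$. The quantity
$$
\frac1{1-\eta}\prod_{i=1}^j\frac{1-R(x^{(i)})}{\gamma^{k_i}-1}
$$
has mean $\sum_j(1-C)^j=1/C$ and modulus below $1.05$. Using it in place of $1/C$ keeps the acceptance probability in $[0,1]$ and leaves its mean unchanged. The move is therefore implemented exactly.

(iii) We store $(1+S_X\Gamma[X,X])^{-1}$ and update it by block inversion. At all times a term has order $k\ge1$ with probability at most $\gamma^{k+1}p_k$, so all moments of the orders are bounded. On average, a step needs ${\cal O}(M^2)$ operations for the update and ${\cal O}(M)$ elements of $G$, each costing ${\cal O}(N)$. This completes the proof of (C). The stored matrix has condition number at most $3$.

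(iv) For real $H$ the multipliers are unnecessary. One can keep $\xi=1$ and use $\nu=R/C>0$, which is the ordinary heat bath for the positive weight in (B). The same coupling estimate applies.

(v) The free energy follows from $\ln(Z/Z_0)=-\beta\int_0^1d\kappa\,\langle V\rangle_{H_0+\kappa V}$, with $\kappa$ sampled uniformly. The estimator of $\beta V$ is bounded by $2M\beta J(1+\Lambda/4)^2\le Mg/2$. Hence ${\cal O}(M^2/\delta^2)$ independent runs, each of ${\cal O}(M\ln(M/\delta))$ steps, give $Z$ to relative error $\delta$ with probability at least $3/4$.

Two ingredients of the method have clear precedents. Splitting a product into factors with parity-constrained signs is the device behind the decompositions of Gibbs states in Refs. [8–10]. Representing complex weights by probabilities on a complexified space, including within a heat bath, is due to Weingarten and Salcedo [14]. What is new here is the coupling to time differences, the uniform bound (8), and the positivity and convergence that follow from it.

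The closest rigorous results are those of Bu and Ren [9] and of Han, Zhao and Liu [10]. They obtain mixtures of Gaussian states for sparse or local Hamiltonians at couplings $e^{-{\cal O}(\beta)}$, and Ref. [9] shows that this scale is optimal for such mixtures in general. We reach exponentially larger couplings because a single field configuration need not describe a physical state. In return, we obtain correlation functions and $Z$, whereas the sampler of Ref. [10] approximates the whole state in trace norm.

Chen *et al.* [15] sample a signed cumulant series in polynomial time. Their algorithm scales better with $N$ for local models and allows any summable interaction. Its coupling threshold, however, involves $\max_{a,\tau}\sum_b|G_{ab}(\tau)|$. This sum grows as a metal is cooled, and it can diverge with $N$ at fixed $T$ and $\|h\|$. For example, it grows as $\sqrt N$ when $h$ is a normalized symmetric Hadamard matrix. Our condition involves only $\|h\|$.

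Polynomial-time Monte Carlo at arbitrary coupling is known for attractive models with Kramers symmetry [16], which do not include the doped repulsive case. For particular two-dimensional Fermi surfaces, renormalized expansions converge at much lower temperatures than ours [17], but they do not provide positive weights.

As an application, take the square-lattice Hubbard model with hopping $t$, interaction $U$ and chemical potential $\mu$. We write the interaction as $U(n_{i\uparrow}-\frac12)(n_{i\downarrow}-\frac12)$. Then $M=N/2$, $J=|U|$ and $\|h\|\le4|t|+|\mu-U/2|$. The average sign is exactly $1$, at every size and doping, when
$$
|U|<\frac{T\ln17}{\big[4+\frac4\pi(1+\ln\beta W)\big]^2}.
$$
Further-neighbor hopping, disorder and Zeeman splitting change only $W$.

For $|U|\le T/(48\Lambda^2)$, a correlation function is obtained to accuracy $\delta$ in ${\cal O}\big(B_m^2\,\delta^{-2}N^3\ln(B_mN/\delta)\big)$ operations. This covers the $d$-wave pairing correlation, and also the momentum distribution because $G^X$ is bounded in operator norm. It remains true with orbital magnetic fields or spin-orbit coupling.

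The constants are small. At $W/T=20$ the two conditions are about $|U|<0.034\,T$ and $|U|\le2.5\times10^{-4}\,T$. They do not reach the $U=4t$ low-temperature calculations of Ref. [4].

For Hamiltonians of the general form (1), however, the linear scale in (C) cannot be improved unless NP = RP. Take $h=0$ and a repulsion $U(n_a-\frac12)(n_b-\frac12)$ on the edges of a 3-regular graph. This is an antiferromagnetic Ising model. When $\tanh(\beta U/4)>1/2$, its partition function has no polynomial-time randomized approximation scheme unless NP = RP [18]. That threshold corresponds to a fixed value $g\approx750$. Whether the logarithm in $\Lambda$ is necessary remains open.

To summarize, auxiliary fields coupled to time differences give an exact representation of the grand-canonical trace with a uniformly bounded fermion matrix. For couplings up to order $T/\ln^2(W/T)$, the sign problem disappears without a constraint, the phase problem is removed by a positive Markov chain, and the cost is provably polynomial. No assumption on filling, lattice symmetry, dimension or hopping range is needed.

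---

[1] R. Blankenbecler, D. J. Scalapino, and R. L. Sugar, Phys. Rev. D **24**, 2278 (1981).

[2] C. Wu and S.-C. Zhang, Phys. Rev. B **71**, 155115 (2005).

[3] E. Y. Loh *et al.*, Phys. Rev. B **41**, 9301 (1990).

[4] S. Zhang, Phys. Rev. Lett. **83**, 2777 (1999); arXiv:cond-mat/9909091.

[5] Y.-Y. He, M. Qin, H. Shi, Z.-Y. Lu, and S. Zhang, arXiv:1811.07290.

[6] Y. Liu, M. Cho, and B. Rubenstein, arXiv:1806.02848.

[7] Z.-Y. Xiao, H. Shi, and S. Zhang, arXiv:2305.09575.

[8] A. Ramkumar, Y. Cai, Y. Tong, and J. Jiang, arXiv:2505.09730, building on the result for spins of A. Bakshi, A. Liu, A. Moitra, and E. Tang, arXiv:2403.16850.

[9] K. Bu and Y. Ren, arXiv:2609.09608.

[10] Z. Han, Y. Zhao, and Z.-W. Liu, arXiv:2609.35159.

[11] A. N. Rubtsov, V. V. Savkin, and A. I. Lichtenstein, Phys. Rev. B **72**, 035122 (2005); see also S. M. A. Rombouts, K. Heyde, and N. Jachowicz, Phys. Rev. Lett. **82**, 4155 (1999).

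[12] W. Pedra and M. Salmhofer, arXiv:0707.2810.

[13] R. Bubley and M. Dyer, in *Proc. 38th IEEE Symposium on Foundations of Computer Science* (1997), p. 223.

[14] D. Weingarten, Phys. Rev. Lett. **89**, 240201 (2002); L. L. Salcedo, J. Math. Phys. **38**, 1710 (1997); Phys. Rev. D **94**, 074503 (2016).

[15] H. Chen, C. Rouzé, J. Chen, J. Jiang, S. O. Scalet, Y. Zhan, G. K.-L. Chan, L. Ying, and Y. Tong, arXiv:2512.12010.

[16] C. Rayudu, J. Takahashi, O. Parekh, and A. Zhao, arXiv:2611.10039.

[17] G. Benfatto, A. Giuliani, and V. Mastropietro, Ann. Henri Poincaré **7**, 809 (2006).

[18] A. Sly and N. Sun, Ann. Probab. **42**, 2383 (2014); A. Galanis, D. Štefankovič, and E. Vigoda, Combin. Probab. Comput. **25**, 500 (2016).
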